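\documentclass[12pt,oneside]{amsart}
\usepackage{amsfonts,amsthm,amssymb,amsmath}

\title[Geodesic simplices and bounded cohomology]{Geodesic simplices and bounded cohomology of symmetric spaces of non-compact type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Thm}[Lem]{Theorem}
\theoremstyle{definition}
\newtheorem*{Def}{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Pos}{Pos}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\begin{abstract}
We show that every invariant differential form on a symmetric space of non-compact type has uniformly bounded absolute integral over geodesic simplices. This answers a question of Dupont from 1979. In top degree, it extends positivity of the simplicial volume from closed locally symmetric spaces to those of $\Q$-rank one. In general, it shows that the comparison map from continuous bounded cohomology is onto for every connected semisimple Lie group with finite center. We also show that this map need not be injective, which disproves Monod's isomorphism conjecture.
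\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a symmetric space of non-compact type, and let $G=\mathrm{Isom}(X)^0$. Lafont and Schmidt \cite{LS} proved that the closed quotients of $X$ have positive simplicial volume (for the factor $SL_3(\R)/SO_3(\R)$, see \cite{Bu}). Dually, the volume form of $X$ defines a bounded cohomology class.

The volume form is one of the $G$-invariant forms on $X$, which together make up the continuous cohomology of $G$. Dupont \cite{D1} turned each of them into a cocycle by integrating it over geodesic simplices, and he asked in \cite{D2} whether these cocycles are bounded. The weaker question of whether each class has \emph{some} bounded representative is Problem A$'$ in Monod's ICM address \cite{Mo}. We answer both questions.

\vskip 10pt
\noindent{\bf Main Theorem:} For every $G$-invariant $k$-form $\omega$ on $X$ there is a constant $C(X,\omega)$ such that all geodesic $k$-simplices $\sigma$ in $X$ satisfy
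$$\int |\sigma^*\omega|\leq C(X,\omega).$$
In particular, the volumes of the top-dimensional geodesic simplices in $X$, counted with multiplicity, have a finite supremum $v(X)$.
\vskip 10pt

The theorem of \cite{LS} follows from the top-degree case, with no exceptional factors. We extend that theorem to all degrees, and also to non-compact manifolds.

\vskip 5pt
\noindent{\bf Corollary A:} For every connected semisimple Lie group $G$ with finite center, the comparison map $H^*_{cb}(G;\R)\to H^*_c(G;\R)$ is surjective.

\vskip 5pt
\noindent{\bf Corollary B:} If $\Gamma<\mathrm{Isom}(X)^0$ is a torsion-free lattice which is cocompact or of $\Q$-rank one, then $M=\Gamma\backslash X$ satisfies $\|M\|\geq \Vol(M)/v(X)>0$.
\vskip 5pt

The natural strengthening of Corollary A is that the comparison map is always an isomorphism. This is Problem A of \cite{Mo}, known as Monod's isomorphism conjecture. It is false.

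\vskip 5pt
\noindent{\bf Theorem C:} The comparison map fails to be injective
\begin{enumerate}
\item in each of the degrees $5,7,\ldots,2n-1$ for $SL_n(\C)$, $n\geq3$;
\item in degree $5$ for $SU(p,q)$, $p,q\geq 2$;
\item in degree $7$ for $SL_n(\R)$, $n\geq4$, for $Sp_{2n}(\R)$, $n\geq 3$, and for $SO_0(p,q)$, $p,q\geq3$.
\end{enumerate}
\vskip 5pt

Dupont's cocycles were known to be bounded in rank one \cite{Th}, \cite{IY}, and in degree two \cite{D2}, \cite{DT}, \cite{CO}. Gromov \cite{Gr} proved that primary characteristic classes of flat bundles are bounded. From this, Hartnick and Ott \cite{HO} deduced Corollary A for a class of groups which includes the Hermitian ones. The barycenter method of \cite{LS} was carried to a range of high degrees by Lafont and Wang \cite{LW} and by Wang \cite{Wa}; see also \cite{KK2}. Borel classes of low degree have been treated using polylogarithms \cite{Go}, \cite{BBI}. Corollary B has predecessors for amenable cusp groups \cite{LoS2}, \cite{BKK} and for products of rank one spaces \cite{KK1}. Injectivity of the comparison map holds in degree two \cite{BM} and, for various groups, in degrees three and four (see \cite{GCQ} and its references).

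A geodesic simplex of small dimension can have arbitrarily large volume, so the Main Theorem cannot follow from a volume bound. We use instead that an invariant form is small as soon as one of its arguments almost commutes with the others. After embedding $X$ in a space of positive definite matrices, we factor each geodesic simplex through a map $\Phi$ defined on a Euclidean space of fixed dimension. Commutators of derivatives of $\Phi$ are controlled by the Hessian of the logarithm of an exponential sum. This gives exponential decay, and o-minimality bounds the multiplicities which appear when we integrate.

The map $\Phi$ is built from classical ingredients: the parallel sum \cite{AD}, the expression of matrix means through parallel sums \cite{KA}, and the realization of networks as Schur complements \cite{Be}. Affine simplices of positive definite matrices, which we use for Theorem C, appear in the work of Savage \cite{Sa} and Hamida \cite{Ha}. Tamburelli \cite{Ta} recently bounded the volume of top-dimensional projective simplices in irreducible divisible convex domains. His argument is different, but it also works in logarithmic coordinates.

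\section{Background}

\subsection{Geodesic simplices and bounded cohomology}

For $x,y\in X$, let $t\mapsto x\#_ty$, $t\in[0,1]$, be the geodesic from $x$ to $y$.

\begin{Def}
The \emph{geodesic simplex} with vertices $x_0,\ldots,x_k$ is the smooth map
$$\sigma:[0,1]^k\to X,\qquad \sigma(t)=\big(\cdots((x_0\#_{t_1}x_1)\#_{t_2}x_2)\cdots\big)\#_{t_k}x_k.$$
\end{Def}

It factors through the usual collapse $[0,1]^k\to\Delta^k$, which is a diffeomorphism on interiors, and so defines a singular simplex, the iterated geodesic cone. Replacing each singular simplex by the geodesic simplex with the same vertices gives a $G$-equivariant chain map $st$ which does not increase $\ell^1$-norms. Geodesic homotopies give an equivariant chain homotopy from $st$ to the identity. Both $st$ and this homotopy preserve the chains supported in any given convex set.

The seminorm $\|a\|_1$ of a real homology class is the infimum of the $\ell^1$-norms of the cycles representing it. The simplicial volume $\|M\|$ of an oriented manifold is the seminorm of its fundamental class, where locally finite cycles are used if $M$ is not compact \cite{Gr}.

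The groups $H^*_c(G;\R)$ are computed from the $G$-invariant continuous functions on $G^{*+1}$, with the homogeneous coboundary $\delta$. The bounded functions give $H^*_{cb}(G;\R)$, and the inclusion of complexes induces the comparison map.

\begin{Thm}[van Est; Dupont \cite{D1}]\label{vanEst}
Let $G$ be connected and semisimple with finite center, let $X$ be its symmetric space, and let $o\in X$. For an invariant $k$-form $\omega$, let $c_\omega(g_0,\ldots,g_k)$ be its integral over the geodesic simplex with vertices $g_0o,\ldots,g_ko$. Then $\omega\mapsto[c_\omega]$ is an isomorphism $\Omega^k(X)^G\to H^k_c(G;\R)$.
\end{Thm}

\subsection{Invariant forms}

Let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be the Cartan decomposition, so that $\Omega^*(X)^G=(\Lambda\mathfrak p^*)^{\mathfrak k}$. From now on, forms may be complex valued. There are two basic sources of invariant forms.

\begin{itemize}
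\item \emph{Characteristic forms} are obtained by substituting the $\mathfrak k$-valued $2$-form $(\xi,\xi')\mapsto[\xi,\xi']$ into a homogeneous invariant polynomial on $\mathfrak k$ of positive degree.
\item \emph{Trace forms} are the forms $\tr(\theta^d)$, where $d\geq3$ is odd and $\theta$ is the matrix valued $1$-form $\xi\mapsto\rho(\xi)$ given by a finite dimensional complex representation $\rho$ of $\mathfrak g$.
\end{itemize}

Let $U$ be the simply connected compact group with Lie algebra $\mathfrak k\oplus i\mathfrak p$, let $\vartheta$ be its involution, and let $K_u$ be the fixed subgroup of $\vartheta$, which is connected. We recall the structure theorem for compact symmetric pairs (see \cite[Chapter X, in particular \S10.26]{GHV}).

\begin{Thm}[H. Cartan]\label{Cartan}
The image of the pullback $H^*(U/K_u)\to H^*(U)$ is generated by the primitive classes $x$ with $\vartheta^*x=-x$. Its kernel is the ideal generated by the characteristic classes of positive degree of the bundle $U\to U/K_u$.
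\end{Thm}

We need the following standard consequence.

\begin{Lem}\label{generators}
The unital algebra $(\Lambda\mathfrak p^*)^{\mathfrak k}$ is generated by characteristic forms and trace forms.
\end{Lem}

\begin{proof}
Identify this algebra with $H^*(U/K_u)$ via $\mathfrak p\cong i\mathfrak p$, and let $j:U/K_u\to U$ send $uK_u$ to $u\vartheta(u)^{-1}$. If $x$ is primitive, then $j^*x$ pulls back to $x-\vartheta^*x$ on $U$. By Theorem \ref{Cartan} and induction on the degree, the characteristic classes and the classes $j^*x$ generate.

Represent $x$ by a bi-invariant $d$-form. Then $j^*x$ is an invariant form, equal at the base point to $2^d$ times the restriction of $x$ to $i\mathfrak p$. It remains to see that $x$ is a linear combination of trace forms. The Cartan map sends the invariant polynomials of degree $m$ onto the primitive forms of degree $2m-1$, and takes $\tr(\rho(\xi)^m)$ to a multiple of $\tr(\theta^{2m-1})$ \cite[Chapter VI]{GHV}. These polynomials span the invariant polynomials of degree $m$ \cite[\S23.1]{Hu}, and they vanish for $m=1$.
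\end{proof}

\subsection{Positive definite matrices}\label{embedding}

Choose finitely many representations $(\rho_b,V_b)$ which provide enough trace forms for Lemma \ref{generators}, and whose direct sum $(\rho,V)$ is faithful. Put $n=\dim V$. Give $V$ a $U$-invariant Hermitian product for which the $V_b$ are orthogonal. We use the following notation.

\begin{itemize}
\item $\Pos(V)$ is the cone of positive definite Hermitian operators.
\item $\mathfrak m$ is the space of Hermitian operators preserving each $V_b$. It contains $\rho(\mathfrak p)$.
\item $A:B=(A^{-1}+B^{-1})^{-1}$ is the parallel sum of $A,B\in\Pos(V)$.
\item $\|\cdot\|$ is the operator norm, and $|w|=\max_i|w_i|$ for $w\in\R^N$.
\end{itemize}

We identify $X$ with $\exp\rho(\mathfrak p)\subset\Pos(V)\cap\mathfrak m$. The connected group with Lie algebra $\rho(\mathfrak g)$ acts by $A\mapsto gAg^*$, and it contains $A^{1/2}$ for each $A\in X$. Geodesics and invariant forms are therefore given by
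\begin{align}
A\#_tB&=A^{1/2}(A^{-1/2}BA^{-1/2})^tA^{1/2},\label{geodesic}\\
\omega_A(Z_1,\ldots,Z_k)&=\omega_I(A^{-1/2}Z_1A^{-1/2},\ldots,A^{-1/2}Z_kA^{-1/2}).\label{translate}
\end{align}
Formula \eqref{geodesic} defines geodesic simplices in all of $\Pos(V)$. The operations $+$, $:$ and $\#_t$ commute with $A\mapsto gAg^*$ for every $g\in GL(V)$.

\subsection{O-minimality}

A set or map is \emph{definable} if it is first-order definable, with parameters, in $(\R,+,\cdot,<,\exp)$. Wilkie \cite{Wi} proved that this structure is o-minimal. This has the following consequences \cite[Chapters 3, 6 and 7]{vdD}.

\begin{Thm}\label{omin}
Let $Z\subset\R^a\times\R^b$ be definable, with fibers $Z_x\subset\R^b$.
\begin{enumerate}
\item There is a definable map selecting a point in each non-empty $Z_x$.
\item The number of connected components of $Z_x$ is bounded independently of $x$.
\end{enumerate}
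Moreover, a definable map on an open subset of $\R^k$ is $C^1$ on an open subset of full measure.
\end{Thm}

\section{Proof of the Main Theorem}

We may assume that $k\geq1$. We first prove two general lemmas, then define the map $\Phi$ and verify four properties which together give the theorem.

A \emph{potential of degree at most $D$} on $\R^N$ is a function
$$F(s)=\log\sum_{m\in S}c_me^{\langle m,s\rangle},\qquad \emptyset\neq S\subset\{0,\ldots,D\}^N,\quad c_m>0.$$
The weights $p_m(s)=c_me^{\langle m,s\rangle-F(s)}$ form a probability distribution on $S$. The second derivative $F''_s(w):=\partial_w^2F(s)$ is the variance of $\langle m,w\rangle$ for this distribution. The point of the next lemma is that its constant does not depend on the $c_m$.

\begin{Lem}\label{integration}
Let $F$ be a potential of degree at most $D$ on $\R^N$, let $\kappa>0$, and let $\eta$ be a continuous $k$-form on $\R^N$ such that
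$$|\eta_s(w_1,\ldots,w_k)|\leq F''_s(w_1)^\kappa\quad\text{whenever } |w_1|,\ldots,|w_k|\leq1.$$
Let $O\subset\R^k$ be open and let $f:O\to\R^N$ be $C^1$. Suppose that for every linear map $L:\R^N\to\R^k$, each fiber of $L\circ f$ contains at most $\nu$ regular points. Then $\int_O|f^*\eta|\leq C\nu$, where $C=C(N,D,k,\kappa)$.
\end{Lem}

\begin{proof}
Fix $s$, and let $m_0\in S$ have maximal weight. Successively choose $m_j$ of maximal weight among the points of $S$ outside the affine span of $m_0,\ldots,m_{j-1}$, until the process ends with some $m_r$. Put $\ell_j=\langle m_j-m_0,\cdot\rangle$ for $1\leq j\leq r$, and add coordinate functionals to get a basis $\ell_1,\ldots,\ell_N$. Only finitely many bases can occur for given $N$ and $D$, so the dual basis satisfies $|e_j|\leq C$.

If $m\in S$ and $\langle m-m_0,e_j\rangle\neq0$, then $j\leq r$ and $m$ lies outside the affine span of $m_0,\ldots,m_{j-1}$, so $p_m\leq p_{m_j}$. Since
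$$F''_s(e_j)\leq\sum_mp_m\langle m-m_0,e_j\rangle^2,$$
we get $F''_s(e_j)\leq Cp_{m_j}$ for $j\leq r$, and $F''_s(e_j)=0$ for $j>r$. As $\eta$ is alternating, the hypothesis applies to each of its arguments. Hence $\eta_s(e_{j_1},\ldots,e_{j_k})$ vanishes if some $j_a>r$, and otherwise
\begin{equation}\label{coefficients}
|\eta_s(e_{j_1},\ldots,e_{j_k})|\leq C\min_ap_{m_{j_a}}^\kappa\leq C\prod_{a=1}^k\big(p_{m_{j_a}}/p_{m_0}\big)^{\kappa/k}.
\end{equation}

For $\mu=(\mu_0,\ldots,\mu_k)\in S^{k+1}$, consider the affine map
$$L_\mu:\R^N\to\R^k,\qquad L_\mu(s)=\big(\log(p_{\mu_a}(s)/p_{\mu_0}(s))\big)_{a=1}^k.$$
Its linear part has components $\langle\mu_a-\mu_0,\cdot\rangle$. Let $h(y)=\exp(\frac\kappa k\sum y_a)$ on $(-\infty,0]^k$, and $h=0$ elsewhere. Expanding $\eta_s$ in the forms $\ell_{j_1}\wedge\cdots\wedge\ell_{j_k}$ and using \eqref{coefficients}, we obtain at every point of $O$
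$$|f^*\eta|\leq C\sum_{\mu\in S^{k+1}}h(L_\mu\circ f)\,|\mathrm{Jac}(L_\mu\circ f)|\,dt.$$
By the area formula, each summand has integral at most $\nu\int h=\nu(k/\kappa)^k$. There are at most $(D+1)^{N(k+1)}$ summands.
\end{proof}

A \emph{pencil} on a Hermitian space $W$ is a map $M(s)=\sum_{i=1}^Ne^{s_i}M_i$, where the $M_i$ are positive semidefinite and their sum is positive definite. Given a pencil, put
$$P_i=M^{-1/2}e^{s_i}M_iM^{-1/2},\qquad P(w)=\sum_iw_iP_i.$$
Then $P_i\geq0$ and $\sum P_i=I$, so $\|P(w)\|\leq|w|$. We write $w^2$ for the vector $(w_i^2)$.

\begin{Lem}\label{pencil}
The function $F=\log\det M$ is a potential of degree at most $\dim W$. We have $P(w^2)\geq P(w)^2$, and
\begin{gather}
F''(w)=\tr\big(P(w^2)-P(w)^2\big)=\sum_{i<j}\tr(P_iP_j)(w_i-w_j)^2,\label{hessian}\\
\|[P(w),P(w')]\|\leq2N\,F''(w)^{1/2}|w'|.\label{pencilcomm}
\end{gather}
\end{Lem}

\begin{proof}
For the first assertion, write each $M_i$ as a sum of operators $vv^*$ and apply the Cauchy--Binet formula. Differentiating $\log\det M$ twice gives the first equality in \eqref{hessian}, and $\sum P_i=I$ gives the second. Next,
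$$P(w^2)-P(w)^2=\sum_j(P(w)-w_j)P_j(P(w)-w_j)\geq0.$$
Taking traces shows that $\|(P(w)-w_j)P_j^{1/2}\|^2\leq F''(w)$. Therefore $[P(w),P_j]=[P(w)-w_j,P_j]$ has norm at most $2F''(w)^{1/2}$, and \eqref{pencilcomm} follows.
\end{proof}

Now let $\sigma$ be the geodesic simplex with vertices $A_0,\ldots,A_k\in X\subset\Pos(V)$.

\begin{Def}
Let $N_0=1$ and $N_j=n(N_{j-1}+1)$. Define $\Phi_j:\R^{N_j}\to\Pos(V)$ by $\Phi_0(s)=e^sA_0$ and
$$\Phi_j(s^{(1)},r_1,\ldots,s^{(n)},r_n)=\sum_{l=1}^n\Big(\Phi_{j-1}(s^{(l)}):e^{r_l}A_j\Big).$$
Put $N=N_k$, $\Phi=\Phi_k$ and $\xi(w)=\Phi^{-1/2}(\partial_w\Phi)\Phi^{-1/2}$.
\end{Def}

The number $N$ depends only on $n$ and $k$. The map $\Phi$ need not take values in $X$, but both $\Phi$ and $\xi(w)$ take values in $\mathfrak m$.

\vskip 10pt
\noindent{\bf Property (1):} The image of $\Phi$ contains $\sigma((0,1)^k)$.

\begin{proof}
Adding a constant $c$ to all variables multiplies $\Phi_j$ by $e^c$, so the image of $\Phi_j$ is closed under positive scalars. By induction on $j$, it suffices to show that for $B,A\in\Pos(V)$ and $0<t<1$ there are $a_l,b_l>0$ with
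\begin{equation}\label{finitemean}
B\#_tA=\sum_{l=1}^n(a_lB:b_lA).
\end{equation}
We may assume that $B=I$ and $A=\mathrm{diag}(x_1,\ldots,x_n)$. Put $v(r)=(x_i/(x_i+r))_i\in\R^n$. Euler's integral gives
$$(x_i^t)_i=\frac{\sin\pi t}{\pi}\int_0^\infty v(r)\,r^{t-1}\,dr.$$
This vector lies in the closure of the convex cone generated by the $v(r)$. Any linear functional which is non-negative on the cone, and not identically zero there, is positive on the integral. Thus the integral lies in the relative interior, and hence in the cone itself.

By Carath\'eodory's theorem it equals $\sum_{l=1}^na_lv(r_l)$ with $r_l>0$. Splitting terms if necessary, we may take all $a_l>0$. Then \eqref{finitemean} holds with $b_l=a_l/r_l$.
\end{proof}

\noindent{\bf Property (2):} There are an open set $O\subset(0,1)^k$ of full measure and a $C^1$ map $f:O\to\R^N$ with $\Phi\circ f=\sigma$ on $O$. The map $f$ satisfies the hypothesis of Lemma \ref{integration} with $\nu=\nu(n,k)$.

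\begin{proof}
We let the tuple of vertices $\mathbf A$ range over $\Pos(V)^{k+1}$. The relation $E=B\#_tA$ holds exactly when there are $g\in GL_n(\C)$ and $y\in\R^n$ with
$$B=gg^*,\qquad A=g\,\mathrm{diag}(e^{y_i})\,g^*,\qquad E=g\,\mathrm{diag}(e^{ty_i})\,g^*.$$
So $\sigma_{\mathbf A}(t)$ is a definable function of $(\mathbf A,t)$. Also $\Phi_{\mathbf A}(s)$ is definable, being rational in $\mathbf A$ and the $e^{s_i}$. By Property (1) and Theorem \ref{omin}, there is a definable map $(\mathbf A,t)\mapsto f_{\mathbf A}(t)$ with $\Phi_{\mathbf A}(f_{\mathbf A}(t))=\sigma_{\mathbf A}(t)$, and each $f_{\mathbf A}$ is $C^1$ on an open set $O$ of full measure.

The sets $\{t\in(0,1)^k\mid Lf_{\mathbf A}(t)=y\}$ form a definable family with parameters $(\mathbf A,L,y)$. They therefore have at most $\nu(n,k)$ components. A regular point of $L\circ f_{\mathbf A}$ in $O$ is isolated in its fiber, and so is one of these components.
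\end{proof}

\noindent{\bf Property (3):} There is a potential $F$ of degree at most $2nN$ such that
$$\|\xi(w)\|\leq|w|,\qquad\|[\xi(w),\xi(w')]\|\leq(2N+2)F''(w)^{1/2}|w'|.$$

\begin{proof}
For a positive definite operator $M$ on $W$ and a surjection $\tau:W\to V$, one has
\begin{equation}\label{schur}
\min_{\tau y=x}\langle My,y\rangle=\langle(\tau M^{-1}\tau^*)^{-1}x,x\rangle.
\end{equation}
We claim that $\Phi(s)=(\tau M(s)^{-1}\tau^*)^{-1}$ for some pencil $M(s)$ and some fixed $\tau$, with $\dim W\leq nN$. The expression $\Phi$ is built from $N$ terms of the form $e^{s_i}A_j$ by sums and parallel sums. For a single term, take $W=V$ and $\tau=I$. Suppose that two expressions are realized by $(W_1,\tau_1)$ and $(W_2,\tau_2)$. Their parallel sum is realized by the direct sum of the pencils, with $\tau(y_1,y_2)=\tau_1y_1+\tau_2y_2$. By \eqref{schur}, their sum is realized by compressing the direct sum to the subspace $\{\tau_1y_1=\tau_2y_2\}$, with $\tau(y_1,y_2)=\tau_1y_1$. This proves the claim.

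The map $Y=M^{-1/2}\tau^*\Phi^{1/2}$ satisfies $Y^*Y=I$. Differentiating $\Phi^{-1}=\tau M^{-1}\tau^*$ gives
$$\xi(w)=Y^*P(w)Y,$$
which proves the first inequality.

Let $Q=I-YY^*$. This is the orthogonal projection onto $\ker Y^*=M^{1/2}\ker\tau$. If $e:\ker\tau\to W$ is the inclusion, then $Q=M^{1/2}e(e^*Me)^{-1}e^*M^{1/2}$. Put $F_1=\log\det M$ and $F_2=\log\det(e^*Me)$, with $F_2=0$ if $\ker\tau=0$. Since $e^*Me$ is also a pencil, $F=F_1+F_2$ is a potential of degree at most $2nN$. Differentiating twice and using $P(w^2)\geq P(w)^2$, we get
\begin{align*}
F_2''(w)&=\tr\big(QP(w^2)\big)-\tr\big(QP(w)QP(w)\big)\\
&\geq\tr\big(QP(w)(I-Q)P(w)\big)\ \geq\ \|QP(w)Y\|^2.
\end{align*}
Finally, with $P=P(w)$ and $P'=P(w')$,
$$[\xi(w),\xi(w')]=Y^*[P,P']Y-(QPY)^*P'Y+Y^*P'(QPY).$$
The first term has norm at most $2NF_1''(w)^{1/2}|w'|$ by \eqref{pencilcomm}. Each of the other two has norm at most $F_2''(w)^{1/2}|w'|$.
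\end{proof}

\noindent{\bf Property (4):} The form $\omega_I$ on $\rho(\mathfrak p)$ extends to an alternating form $\tilde\omega$ on $\mathfrak m$ such that, for all arguments in the unit ball,
\begin{equation}\label{controlled}
|\tilde\omega(z,\xi_2,\ldots,\xi_k)|\leq C\sum_{j=2}^k\|[z,\xi_j]\|,
\end{equation}
where $C$ depends only on $X$ and $\omega$.

\begin{proof}
Forms of positive degree on $\mathfrak m$ which satisfy an estimate of this kind are closed under linear combinations and wedge products. So it suffices to extend the generators of Lemma \ref{generators}.

A characteristic form is a polynomial without constant term in the $2$-forms $\lambda([\xi,\xi'])$, where $\lambda$ is a linear functional on $\rho(\mathfrak k)$. Extending $\lambda$ real-linearly to $\mathrm{End}(V)$ gives a $2$-form on $\mathfrak m$ which satisfies \eqref{controlled}.

A trace form of $\rho_b$ extends as $\tr(\theta^d)$, where now $\theta(\xi)=\xi|_{V_b}$. Since $d\geq3$ is odd, graded cyclicity of the trace gives
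\begin{equation}\label{contraction}
\iota_z\tr(\theta^d)=d\cdot\tr\big(\theta(z)\theta^{d-1}\big)=\frac d2\tr\big([\theta(z),\theta]\,\theta^{d-2}\big).
\end{equation}
This implies \eqref{controlled}.
\end{proof}

We can now finish the proof. Define a smooth $k$-form on $\R^N$ by
$$\eta(w_1,\ldots,w_k)=\tilde\omega(\xi(w_1),\ldots,\xi(w_k)).$$
By Properties (3) and (4), $|\eta(w_1,\ldots,w_k)|\leq CF''(w_1)^{1/2}$ when all $|w_j|\leq1$. On $O$ we have $\xi(\partial_jf)=\sigma^{-1/2}(\partial_j\sigma)\sigma^{-1/2}$, and this lies in $\rho(\mathfrak p)$ because $\sigma$ takes values in $X$. Hence $\sigma^*\omega=f^*\eta$ on $O$, by \eqref{translate}. Property (2) and Lemma \ref{integration} now give
$$\int|\sigma^*\omega|=\int_O|f^*\eta|\leq C(X,\omega),$$
since none of the constants depends on the vertices. The Main Theorem is proved.

\section{Applications}

\subsection{Surjectivity of the comparison map}

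By the Main Theorem, all the cocycles $c_\omega$ of Theorem \ref{vanEst} are bounded. This proves Corollary A. In particular, the Borel classes of $SL_n(\C)$ and $SL_n(\R)$ are bounded in every degree.

\subsection{Norms of homology classes}\label{norms}

Let $Z$ be a connected CW complex and let $\varphi:\pi_1(Z)\to G$ be a homomorphism. Pulling back $c_\omega$ gives the Milnor--Wood type inequality
$$|\langle\varphi^*[c_\omega],a\rangle|\leq C(X,\omega)\,\|a\|_1\qquad\text{for all }a\in H_k(Z;\R).$$
For a closed manifold $M=\Gamma\backslash X$ and the volume form, this reads $\Vol(M)\leq v(X)\|M\|$. More generally, if $a\in H_k(M;\R)$ is Poincar\'e dual to a non-zero invariant form $\omega'$, then $\|a\|_1>0$. Indeed, the invariant form $*\omega'$ pairs non-trivially with $a$.

\subsection{Simplicial volume in $\Q$-rank one}

We prove the remaining case of Corollary B. Reduction theory in $\Q$-rank one (see \cite{Pr}, \cite{Le}) provides a $\Gamma$-invariant family of disjoint closed horoballs, with finitely many orbits, such that removing their interiors leaves a compact manifold with boundary $M_0\subset M$. Shrinking the horoballs by a distance $T$ gives manifolds $M_T$ which are diffeomorphic to $M_0$ and exhaust $M$.

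Let $z$ be a relative fundamental cycle of $(M_T,\partial M_T)$. Horoballs are convex, so $st(z)$ is a relative cycle of $(M,M\setminus\mathrm{int}\,M_T)$ homologous to $z$. For any smooth $\chi:M\to[0,1]$ with compact support in $\mathrm{int}\,M_T$, it follows that
$$\int_M\chi\,dV=\int_{st(z)}\chi\,dV\leq v(X)\|z\|_1.$$
Thus $\Vol(M_T)\leq v(X)\|M_T,\partial M_T\|=v(X)\|M_0,\partial M_0\|$. The relative simplicial volume of a compact manifold is at most the simplicial volume of its interior \cite{Gr}, so $\|M_0,\partial M_0\|\leq\|M\|$. Letting $T\to\infty$ proves Corollary B.

\subsection{Failure of injectivity}

We now prove Theorem C. Fix an odd $d\geq3$ and a Hermitian space $V$ of dimension $n$. We will construct an invariant $(d+1)$-cochain $q$ on $\Pos(V)$ such that $\delta q$ is bounded, while $q$ is unbounded on a family of cycles of bounded $\ell^1$-norm. For $n=d=3$, such a cochain is suggested by Goncharov's weight three complex \cite{Go}, together with the boundedness of $\log|x|$ times the Bloch--Wigner dilogarithm. The proof below does not use that complex.

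In this subsection $C$ depends only on $n$ and $d$, and $\kappa=1/(4d+12)$. For a form $\psi$, we let $|\psi|$ be the largest absolute value of its coefficients in the coordinates $s_i$.

\vskip 5pt
\noindent{\bf Step 1: The forms.}
Let $k\in\{d+1,d+2\}$ and $A_0,\ldots,A_k\in\Pos(V)$. Consider the pencil $M(s)=\sum_{i=0}^ke^{s_i}A_i$, with $P_i$ and $F$ as in Lemma \ref{pencil}. For $I\subset\{0,\ldots,k\}$, let $\partial_I=\sum_{i\in I}\partial/\partial s_i$, let $\iota_I$ be contraction with $\partial_I$, and put
$$\eps_I=F''(\partial_I)=\sum_{i\in I,\ l\notin I}\tr(P_iP_l)\leq n.$$
This is positive when $I$ is proper and non-empty. We omit braces from small index sets. Define
\begin{gather*}
r_i=\eps_i^{\,d+3-k}\prod_{j\neq i}\eps_{ij},\qquad R=\sum_ir_i,\qquad a_i=r_i/R,\\
\beta=\tr\big((M^{-1}dM)^d\big),\qquad\gamma=\sum_ia_i\,ds_i-\frac1n\,dF,\qquad\Omega=\gamma\wedge\beta.
\end{gather*}
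The form $\beta$ is closed and equals $\tr((\sum P_i\,ds_i)^d)$. Also $|\beta|,|\gamma|\leq C$. By \eqref{pencilcomm}, \eqref{contraction} and the inequality $\tr(P_i^2P_l^2)\leq\tr(P_iP_l)$, we have
\begin{equation}\label{split}
|\iota_I\beta|\leq C\eps_I^{1/2},\qquad\|P_iP_l\|\leq\eps_I^{1/2}\quad(i\in I,\ l\notin I).
\end{equation}
Both $\beta$ and $\gamma$ are invariant under translation along $(1,\ldots,1)$, and both have zero contraction with this vector. They therefore descend to $\R^{k+1}/\R(1,\ldots,1)$. We identify this quotient with the interior of $\Delta^k$ by $t_i=e^{s_i}/\sum_je^{s_j}$.

Each $r_i$ is a product of $d+3$ factors $\eps_I$ with $i\in I$ and $|I|\leq2$. So one such set $I$ has $\eps_I\leq R^{1/(d+3)}$. In a product $P_{i_1}\cdots P_{i_d}$ with distinct indices, the set chosen in this way for $i_2$ omits $i_1$ or $i_3$. Then \eqref{split} gives $|\beta|\leq CR^{2\kappa}$. Using $\min(1,x)\leq x^{2\kappa}$, we deduce that for every $I$
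\begin{equation}\label{absorb}
\min\big(1,\eps_I^{1/2}/R\big)\,|\beta|\leq C\eps_I^\kappa.
\end{equation}
If $i\in I$ and $|I|\leq2$, then $r_i\leq C\eps_I^{1/2}$, and so
\begin{equation}\label{small}
a_i|\beta|\leq C\eps_I^\kappa.
\end{equation}

For the distribution $p_m$ attached to $F$, let $\bar m_I$ be $\sum_{i\in I}m_i$ minus its mean. Then $\eps_J=\mathbb E(\bar m_J^2)$ and $\partial_I\eps_J=\mathbb E(\bar m_I\bar m_J^2)$. These random variables are bounded by $C$, so $|\partial_I\eps_J|\leq C\min(\eps_J,\eps_I^{1/2})$. The product and quotient rules give
\begin{equation}\label{derivatives}
|\partial_IR|\leq C\min\big(R,\eps_I^{1/2}\big),\qquad|\partial_Ia_i|\leq C\min\big(a_i,\eps_I^{1/2}/R\big).
\end{equation}

\vskip 5pt
\noindent{\bf Step 2: For $k=d+2$, we have $\int_{\Delta^k}|d\Omega|\leq C$.}
We first show that $|\iota_Id\Omega|\leq C\eps_I^\kappa$ for every $I$. Write
$$\iota_Id\Omega=\sum_i(\partial_Ia_i)\,ds_i\wedge\beta-\sum_{i\in I}da_i\wedge\beta+d\gamma\wedge\iota_I\beta.$$
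The first term is controlled by \eqref{absorb} and \eqref{derivatives}, and the last by \eqref{split} and \eqref{derivatives}. If $|I|\leq2$, the middle term is controlled by $|da_i|\leq Ca_i$ and \eqref{small}. The same holds if $|I^c|\leq2$, because $\sum_ida_i=0$ and $\eps_I=\eps_{I^c}$.

In the remaining case, $I$ and $I^c$ each have at most $d$ elements. A set of $d$ indices then either meets both of them or equals one of them. The corresponding coefficient of $\beta$ is at most $C\eps_I^{1/2}$, by the second or the first inequality in \eqref{split}, respectively. This controls the middle term.

Any $w$ with $|w|\leq1$ is a multiple of $(1,\ldots,1)$ plus a sum $\sum_hc_h\partial_{I_h}$, where the $I_h$ are its proper superlevel sets and $0\leq c_h\leq2$. By \eqref{hessian}, $F''(w)\geq c_h^2\eps_{I_h}$ for each $h$. Therefore
$$|\iota_wd\Omega|\leq C\sum_hc_h\eps_{I_h}^\kappa\leq CF''(w)^\kappa.$$
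Now apply Lemma \ref{integration} to the inclusion of the hyperplane $s_0=0$, with $\nu=1$.

\vskip 5pt
\noindent{\bf Step 3: The cochain.}
We claim that $q(A_0,\ldots,A_{d+1})=\int_{\Delta^{d+1}}\Omega$ defines a continuous $GL(V)$-invariant cochain, and that $\delta q=\int_{\Delta^{d+2}}d\Omega$. By Step 2, $\delta q$ is then bounded.

Let $C'$ denote constants which may depend, locally uniformly, on the vertices. We have $\eps_j\leq\tr P_j=\partial_jF\leq C't_j$. By \eqref{split} and \eqref{small}, for both values of $k$,
$$|\iota_j\Omega|=\big|(a_j-\partial_jF/n)\beta-\gamma\wedge\iota_j\beta\big|\leq C't_j^\kappa.$$
For a $k$-form on $\R^{k+1}$ which descends to the quotient, all coefficients have the same absolute value. So for $k=d+1$ we get $|\Omega|\leq C'(\min_jt_j)^\kappa$. This bound decays exponentially on the hyperplane $s_0=0$. Thus $q$ is well defined and continuous. It is invariant because $\beta$ and $dF$, and hence the $\eps_I$, do not change under $A_i\mapsto gA_ig^*$.

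To apply Stokes' theorem, put $\chi=R/(R+\zeta)$ with $\zeta>0$. On the slice $\sum e^{s_i}=1$ we have $ds_i=dt_i/t_i$. The form $\beta$ and the functions $F$ and $r_i/t_i$ are smooth on the closed simplex, so $\chi\Omega$ is smooth there. On the facet $t_j=0$ of $\Delta^{d+2}$ we have $r_j=0$ and $\eps_{ij}=\eps_i$. By the choice of the exponent $d+3-k$, the form $\chi\Omega$ restricts to the corresponding form for that facet. Hence
$$\int_{\partial\Delta^{d+2}}\chi\Omega=\int_{\Delta^{d+2}}\chi\,d\Omega+\int_{\Delta^{d+2}}d\chi\wedge\Omega.$$
Since $|\partial_j\chi|\leq|\partial_jR|/R$, the estimates \eqref{absorb} and \eqref{derivatives} give $|\iota_j(d\chi\wedge\Omega)|\leq C't_j^\kappa$ for each $j$, uniformly in $\zeta$. As $\zeta\to0$, we have $\chi\to1$ and $d\chi\to0$ in the interior of each simplex. Dominated convergence proves the claim.

\vskip 5pt
\noindent{\bf Step 4: Growth on prisms.}
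For positive definite $B_0,\ldots,B_d$, let $c(B_0,\ldots,B_d)$ be the integral of $\tr((B^{-1}dB)^d)$ over the affine simplex they span. Let $\Lambda$ be a traceless Hermitian operator on $V$, with eigenspaces $V_b$ and eigenvalues $\lambda_b$. Suppose that $B_0,\ldots,B_d\in\Pos(V)$ commute with $\Lambda$, and let $B_i^b$ be their blocks. We claim that, as $T\to\infty$,
\begin{multline}\label{prism}
\sum_{j=0}^d(-1)^jq(B_0,\ldots,B_j,e^{T\Lambda}B_j,\ldots,e^{T\Lambda}B_d)\\
=T\sum_b\lambda_b\,c(B_0^b,\ldots,B_d^b)+O(1).
\end{multline}

The pencils involved are block diagonal, so $\beta=\sum_b\beta^b$. The proofs of \eqref{split}--\eqref{small} apply to each $\beta^b$, with the $\eps_I$ and $a_i$ of the whole pencil. We may thus treat each $\int\gamma\wedge\beta^b$ separately. Fix $b$. Multiplying a vertex by a positive scalar only translates $s$, so we may replace $e^{T\Lambda}$ by $E=e^{T(\Lambda-\lambda_b)}$, which is the identity on $V_b$.

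In the $j$-th simplex, let $s_j$ and $s_{j'}$ be the variables of $B_j$ and $EB_j$. For $i\neq j$, let $s_i$ be the variable of the vertex $B_i$ or $EB_i$. Make the volume preserving change of variables
$$y_i=s_i\quad(i\neq j),\qquad e^{y_j}=e^{s_j}+e^{s_{j'}},\qquad u=s_{j'}-s_j.$$
The block of the pencil on $V_b$ is $\sum e^{y_i}B^b_i$. So on the slice $y_0=0$ we have $\beta^b=\phi(y)\,dy_1\wedge\cdots\wedge dy_d$, where $\phi$ is independent of $u$, $j$ and $T$, and $\int\phi=c(B^b_0,\ldots,B^b_d)$. This form is smooth on the closed $d$-simplex, and the Jacobian of $y\mapsto t$ is $t_0\cdots t_d$. Hence $|\phi(y)|=O(e^{-\osc y})$, where $\osc y=\max y_i-\min y_i$.

The coordinates $(u,y_1,\ldots,y_d)$ have orientation $(-1)^j$. The contribution of $(b,j)$ to the left side of \eqref{prism} is therefore $\iint\gamma(\partial_u)\phi(y)\,du\,dy$, where
\begin{equation}\label{gammau}
\gamma(\partial_u)=\frac{a_{j'}}{1+e^u}-\frac{a_j}{1+e^{-u}}-\frac1n\,\partial_uF.
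\end{equation}

The first term contributes $O(1)$. This is clear on the region $u\geq0$. On the region $u<0$, we have $|\phi|\leq2|\beta^b|$, and $y$ is within $\log2$ of $\hat s=(s_0,\ldots,s_d)$. So \eqref{small} gives
$$a_{j'}|\phi|\leq(a_{j'}|\phi|)^{1/2}|\phi|^{1/2}=O\big(\eps_{j'}^{\kappa/2}e^{-(\osc\hat s)/2}\big).$$
For fixed $\hat s$, the function $F$ is a potential of degree at most $n$ in the variable $s_{j'}$, with second derivative $\eps_{j'}$. Lemma \ref{integration} with $N=k=1$ gives $\int\eps_{j'}^{\kappa/2}\,ds_{j'}\leq C$. Integrating over $\hat s$ modulo constants then gives a bound independent of $T$. The second term of \eqref{gammau} is handled in the same way, with $j$ and $j'$ exchanged.

For the third term, put
$$F_j(y)=\log\det\Big(\sum_{i<j}e^{y_i}B_i+\sum_{i\geq j}e^{y_i}EB_i\Big).$$
In the $j$-th simplex, $\int\partial_uF\,du=F_j-F_{j+1}$. The sum over $j$ telescopes to $\log\det E=-nT\lambda_b$. The third term thus contributes exactly $T\lambda_b\int\phi$, and \eqref{prism} follows.

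\vskip 5pt
\noindent{\bf Step 5: Conclusion.}
Let $G$ be one of the groups in Theorem C, acting on its standard complex representation $V$. We choose a subgroup $H$ and a degree $d$ as follows.
\begin{enumerate}
\item For $SL_n(\C)$, take $H=SL_{n-1}(\C)$ and any odd $d$ with $3\leq d\leq2n-3$.
\item For $SU(p,q)$, take $H=SL_2(\C)$ and $d=3$.
\item For the other groups, take $H=SL_3(\R)$ and $d=5$.
\end{enumerate}
In each case $\beta_H=\tr((B^{-1}dB)^d)$ is a non-zero invariant form on $X_H=\{hh^*\mid h\in H\}$. It corresponds to a standard generator of the cohomology of $SU(n-1)$, $SU(2)$ or $SU(3)/SO(3)$.

If $G$ is a special linear group, embed $H$ as $\mathrm{diag}(h,I)$, and let $\Lambda=\mathrm{diag}(I,\lambda I)$ be traceless. Otherwise, use a basis adapted to a pair of dual isotropic subspaces, embed $H$ as $\mathrm{diag}(h,(h^*)^{-1},I)$, and let $\Lambda=\mathrm{diag}(I,-I,0)$. In both cases we declare the basis orthonormal. Then $g_T=e^{T\Lambda/2}$ lies in $G$ and centralizes $H$.

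Let $\Gamma<H$ be a torsion-free cocompact lattice \cite{Bo}. The form $\beta_H$ is harmonic, so its class on $\Gamma\backslash X_H$ is non-zero. Consider the cocycle on $\Gamma$ given by
$$c_H(h_0,\ldots,h_d)=\sum_b\lambda_b\,c\big((h_0h_0^*)^b,\ldots,(h_dh_d^*)^b\big).$$
Since $\Pos(V_b)$ is contractible, the $b$-th cocycle in this sum represents the pullback of $\tr((B^{-1}dB)^d)$ under the equivariant map $X_H\to\Pos(V_b)$. Inversion changes the sign of this form. So $c_H$ represents $[\beta_H]$ for the first embedding and $2[\beta_H]$ for the second. Choose a homogeneous $d$-cycle $z$ of $\Gamma$ with $\langle c_H,z\rangle\neq0$.

Let $z_T$ be obtained from $z$ by replacing each tuple $(h_0,\ldots,h_d)$ with
$$\sum_j(-1)^j(h_0,\ldots,h_j,g_Th_j,\ldots,g_Th_d).$$
This prism operator is $H$-equivariant, and $g_Tz=z$ modulo the action of $G$. So $z_T$ is a cycle modulo $G$, and $\|z_T\|_1\leq(d+1)\|z\|_1$. Put $\hat q(x_0,\ldots,x_{d+1})=q(x_0x_0^*,\ldots,x_{d+1}x_{d+1}^*)$ for $x_i\in G$. By \eqref{prism},
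\begin{equation}\label{growth}
\langle\hat q,z_T\rangle=T\langle c_H,z\rangle+O(1).
\end{equation}

By Step 3, $\delta\hat q$ is a bounded continuous cocycle, and it is trivial in $H_c^{d+2}(G;\C)$. Suppose that $\delta\hat q=\delta b$ for a bounded continuous invariant cochain $b$. Then $\hat q-b$ is a continuous cocycle. By Corollary A it is cohomologous to a bounded cocycle $b'$. It follows that $\langle\hat q,z_T\rangle=\langle b+b',z_T\rangle$ stays bounded, which contradicts \eqref{growth}. Hence the real or the imaginary part of $\delta\hat q$ defines a non-zero class in the kernel of the comparison map in degree $d+2$. This proves Theorem C.

\section{Concluding remarks}

We end with some problems that the arguments above do not settle. L\"oh and Sauer \cite{LoS1} showed that the simplicial volume vanishes in $\Q$-rank at least three. Together with Corollary B, this leaves one case.

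\vskip 5pt
\noindent{\bf Question:} Do locally symmetric spaces of $\Q$-rank two have positive simplicial volume?
\vskip 5pt

Our constants depend on the multiplicity $\nu$ of Property (2), which we have not made explicit.

\vskip 5pt
\noindent{\bf Question:} What is the optimal value of $C(X,\omega)$, and how does it compare with the Gromov norm of $[c_\omega]$?
\vskip 5pt

The classes of Theorem C are detected by a non-compact semisimple subgroup which commutes with a split torus. There are no such subgroups in real rank one.

\vskip 5pt
\noindent{\bf Question:} Is the comparison map injective in real rank one? Is its kernel always finite dimensional?
\vskip 5pt

Finally, our proof relies on the algebraic structure of $X$. It does not address Gromov's conjecture, recalled in \cite{LS}, on manifolds with non-positive sectional curvature and negative Ricci curvature.

\end{document}
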